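\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.5in]{geometry}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tH}{\widetilde{H}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Vanishing homology of random complexes]{Vanishing Homology of Generalized Random Simplicial Complexes, One Vertex at a Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of Fowler's vanishing theorem for the cohomology of multi-parameter random simplicial complexes. In place of Garland's method and spectral gap estimates, we use linearity of expectation to show that each new vertex removes a definite fraction of the Betti number. The proof works over every field. A brief addition gives integer coefficients, which answers a question of Fowler.
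\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The multi-parameter complex $X(n,p_1,p_2,\ldots)$ of \cite{Fow15,CF14} is built on the vertex set $[n]=\{1,\ldots,n\}$ in order of dimension: each $i$-simplex whose boundary is present is filled independently with probability $p_i$. The choice $(p,1,1,\ldots)$ gives the random clique complex $X(n,p)$ of \cite{Kah09}, and $(1,\ldots,1,p,0,\ldots)$ gives the Linial--Meshulam complex of \cite{LM06,MW09}. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$.

A basic question is how large the parameters must be for cohomology to vanish in a given degree. Kahle \cite{Kah14} answered it for clique complexes with rational coefficients, and Fowler \cite{Fow15} extended the answer to the multi-parameter model. Both proofs rest on two substantial results. Garland's method \cite{Gar73,BS97} reduces vanishing to a spectral gap in every link of codimension two. The theorem of Hoffman, Kahle and Paquette \cite{HKP12} on eigenvalues of random graphs supplies that gap, once the sizes of the links have been controlled. The other treatments that we know, such as \cite{CF15,HK18}, also go through Garland's method.

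That method is confined to characteristic zero. For Linial--Meshulam complexes, Hoffman, Kahle and Paquette \cite{HKP13} reached all fields, and then the integers, by adding top-dimensional faces one at a time and counting how often the Betti number drops. Their argument uses the complete lower skeleton of that model. For clique complexes, DeMarco, Hamm and Kahn \cite{DHK13} found the sharp threshold for $H_1$ with $\Z/2$ coefficients.

Here we count drops of the Betti number as \emph{vertices} are added. This proves Fowler's theorem without eigenvalues or concentration inequalities.

\subsection{Statement of Results}

Our goal is the main theorem of \cite{Fow15}, Theorem 2 there. We use reduced (co)homology, as the case $k=1$ requires.

\begin{thm}[Fowler]\label{main}
Fix $k\geq 1$ and exponents $\alpha_i\geq 0$ satisfying
\begin{equation}\label{hyp}
\sum_{i=1}^k\alpha_i\binom{k}{i}<1 .
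\end{equation}
If $X\sim X(n,p_1,p_2,\ldots)$ with $p_i=n^{-\alpha_i}$, then w.h.p.\ $\tH^{k-1}(X,\Q)=0$.
\end{thm}

The induction is easiest when every face has its own parameter, as in the lower model of \cite{FMN19}. Let $V$ be a ground set of size $n$, and \emph{mark} each nonempty $S\subseteq V$ independently with probability $p_S$. Let $X$ consist of the sets all of whose nonempty subsets are marked. For $k\geq0$ and $0\leq q\leq1$, we call this random complex \emph{$(k,q)$-dense} if
\begin{equation}\label{dense}
\prod_{S\subseteq\sigma}p_{S\cup\{w\}}\geq q
\qquad\text{for all $w\in V$ and $\sigma\subseteq V\setminus\{w\}$ with $|\sigma|\leq k$.}
\end{equation}
The product includes $S=\emptyset$. It is the probability that $\sigma\cup\{w\}$ is a face, given that $\sigma$ is one. Note that a $(k,q)$-dense complex is $(j,q')$-dense for all $j\leq k$ and $q'\leq q$.

Theorem \ref{main} follows at once from the next estimate.

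\begin{thm}\label{betti}
Let $F$ be a field, let $k\geq0$, and put $c_k=2^{2-2^{k+1}}$. Every $(k,q)$-dense complex $X$ on a ground set of size $n$ satisfies
\[
\E\big[\dim\tH_{k-1}(X,F)\big]\leq (n+1)^{k(k+1)}e^{-c_kqn}.
\]
\end{thm}

The idea is already visible for $H_1$ of a clique complex, and we sketch that case for orientation. Delete a vertex $v$ to obtain a complex $K$. Choose the neighbors of $v$ in two independent rounds, red and blue, each of density at least $p/2$. When $np^2$ is a large multiple of $\log n$, the red vertices typically span a connected graph, and every vertex has a red neighbor. Close up each edge $xy$ of $K$ by two paths through red vertices to a fixed root. The resulting cycles span $H_1(K,F)$, so some of them form a basis. The cycle through $xy$ is coned off by $v$ if $x$ and $y$ are blue, which has probability at least $p^2/4$. On average, then, $v$ kills at least a $p^2/4$ fraction of the basis. It creates no new classes if its link is connected. In general, the connectivity used here is replaced by Theorem \ref{betti} itself in lower degrees.

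The same step, with the logarithm of the order of a group in place of dimension, handles the integers.

\begin{thm}\label{integer}
For each $k\geq0$ there is a constant $C_k\geq1$ such that every $(k,q)$-dense complex $X$ on a ground set of size $n$ satisfies
\[
\P\big[\tH_{k-1}(X,\Z)\neq0\big]\leq (n+1)^{C_k}e^{-qn/C_k}.
\]
In particular, under the hypotheses of Theorem \ref{main}, w.h.p.\ $\tH_{k-1}(X,\Z)=0$.
\end{thm}

Section 2 contains two standard topological facts, and Section 3 describes the effect of one vertex. Theorems \ref{betti} and \ref{main} are proved in Section 4. Section 5, which is not needed for Theorem \ref{main}, treats integer coefficients.

\subsection{Discussion}

Theorem \ref{integer} answers Open Problem 2 of \cite{Fow15}. Malen \cite[Section 4]{Mal23} reduced Kahle's bouquet of spheres conjecture to the clique case of this statement, so we also obtain that conjecture in the following form.

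\begin{cor}\label{bouquet}
Fix $k\geq3$ and $1/(k+1)<\alpha<1/k$. Then w.h.p.\ the clique complex $X(n,n^{-\alpha})$ is homotopy equivalent to a bouquet of $k$-spheres.
\end{cor}

Several ingredients are borrowed. Counting drops in dimension comes from \cite{HKP13}, which is the closest precedent for our argument. So does the plan of reaching $\Z$ in a second stage by means of a bound on torsion. Links of vertices are treated as random complexes with shifted parameters in \cite{Kah09}. Exposure in two rounds is the usual sprinkling of random graph theory. Lemma \ref{carrier} is the classical acyclic carrier construction \cite[\S13]{Mun84}, and similar chain homotopies are used to prove coboundary expansion in \cite{LMM16}. What we believe to be new is their combination in Lemma \ref{kill}, where the first round chooses generators of homology and the second round kills them.

Condition \eqref{hyp} marks the true boundary, since cohomology is nontrivial just beyond it \cite[Theorem 3]{Fow15}. Our bounds give vanishing once $qn$ exceeds a large multiple of $\log n$, but they do not give the best multiple. In particular we do not recover the Poisson limit in the critical window \cite[Theorem 4]{Fow15}, which is a separate result from Theorem \ref{main}.

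\medskip
\noindent\textbf{Open Problem.} Can the argument be refined to locate the critical window for integer homology in the multi-parameter model?

\section{Topological Preliminaries}

\subsection{Basic definitions}

Complexes are finite and contain the empty face, and $\dim\tau=|\tau|-1$. Coefficients lie in a ring $R$, which is a field or $\Z$, and are often omitted from the notation. We orient each face and use the augmented chain complex, in which the empty face generates $C_{-1}$. Its homology is $\tH_*$. Thus $\tH_{-1}(K)$ is $R$ if $K=\{\emptyset\}$ and is $0$ otherwise. Over a field we write $\beta_j(K)=\dim\tH_j(K)$.

For a vertex $v$ not in $L$, the \emph{cone} $v*L$ consists of the sets $\rho$ and $\rho\cup\{v\}$ with $\rho\in L$. All of its reduced homology vanishes.

\subsection{Useful facts}

Suppose that $L\subseteq K$, that $v$ is not a vertex of $K$, and that $X=K\cup(v*L)$. Since $K\cap(v*L)=L$, the Mayer--Vietoris sequence \cite[Section 2.2]{Hat02} gives an exact sequence
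\begin{equation}\label{mv}
\tH_{k-1}(K)\longrightarrow\tH_{k-1}(X)\longrightarrow\tH_{k-2}(L).
\end{equation}

The second fact produces generators of homology with prescribed supports.

\begin{lemma}\label{carrier}
Let $k\geq1$. Suppose that each face $\tau$ of a complex $K$ is assigned a subcomplex $Y_\tau\subseteq K$ containing $\tau$, with $Y_{\tau'}\subseteq Y_\tau$ whenever $\tau'\subseteq\tau$. Suppose also that $\tH_{\dim\tau}(Y_\tau)=0$ whenever $|\tau|<k$. Then there are $(k-1)$-cycles $z_\sigma$ in $Y_\sigma$, one for each $(k-1)$-face $\sigma$ of $K$, whose classes generate $\tH_{k-1}(K)$.
\end{lemma}

\begin{proof}
For faces $\tau$ with $|\tau|<k$ we construct, in order of size, chains $h\tau$ in $Y_\tau$ satisfying
\[
\partial h\tau=\tau-h\partial\tau ,
\]
where $h$ is extended linearly. Let $|\tau|\leq k$, and suppose that $h$ is defined on all smaller faces. The chain $z_\tau=\tau-h\partial\tau$ lies in $Y_\tau$. (For $\tau=\emptyset$ it is the generator of $C_{-1}$.) It is a cycle, because $\partial h(\partial\tau)=\partial\tau-h\partial\partial\tau=\partial\tau$. If $|\tau|<k$, it is therefore the boundary of a chain in $Y_\tau$, and we take that chain as $h\tau$.

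Now every $(k-1)$-cycle $z=\sum a_\sigma\sigma$ of $K$ satisfies $\sum a_\sigma z_\sigma=z-h\partial z=z$.
\end{proof}

\section{Adding a Vertex}

Let $X$ be $(k,q)$-dense on $V$, with $k\geq1$, and put $\lambda=2^{-2^k}$. Fix $v\in V$, let $W=V\setminus\{v\}$, and let $K$ be the complex of faces of $X$ contained in $W$.

We generate the marks on sets containing $v$ in two rounds. Each $S\subseteq W$, including the empty set, is declared \emph{red} with probability $t_S$ and \emph{blue} with probability $t_S$, where
\[
t_S=1-\sqrt{1-p_{S\cup\{v\}}}\;\geq\;\tfrac12\,p_{S\cup\{v\}} .
\]
These choices are independent of each other and of the marks inside $W$, so a set may receive both colors. We mark $S\cup\{v\}$ when $S$ is red or blue, which has the required probability $p_{S\cup\{v\}}$. For $\tau\subseteq W$, define
\begin{align*}
L&=\{\rho\in K:\text{every nonempty $S\subseteq\rho$ is red or blue}\},\\
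Y_\tau&=\{\rho\in K:\text{every nonempty $S\subseteq\rho$ is red or is contained in $\tau$}\}.
\end{align*}
Then $X=K\cup(v*L)$ if $\{v\}$ is marked, and $X=K$ otherwise. Let
\[
\iota\colon\tH_{k-1}(K)\to\tH_{k-1}(X)
\]
be the map induced by inclusion. In either case, by \eqref{mv},
\begin{equation}\label{coker}
\operatorname{coker}\iota\ \text{ embeds in }\ \tH_{k-2}(L).
\end{equation}

\begin{lemma}\label{links}
On the ground set $W$, the complex $K$ is $(k,q)$-dense, while $L$ and each $Y_\tau$ are $(k-1,\lambda q)$-dense.
\end{lemma}

\begin{proof}
The first claim is immediate. To obtain $L$ or $Y_\tau$, keep the mark on a nonempty set $S\subseteq W$ only if $S$ meets the condition in the definition of that complex. The remaining marks are independent and have probabilities $p'_S\geq\frac12p_Sp_{S\cup\{v\}}$. For $w\in W$ and $\sigma\subseteq W\setminus\{w\}$ with $|\sigma|\leq k-1$, condition \eqref{dense} for $w$ and $\sigma\cup\{v\}$ gives
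\[
\prod_{S\subseteq\sigma}p'_{S\cup\{w\}}
\geq 2^{-2^{k-1}}\prod_{T\subseteq\sigma\cup\{v\}}p_{T\cup\{w\}}\geq\lambda q.\qedhere
\]
\end{proof}

Let $A$ be the event that $\tH_{\dim\tau}(Y_\tau)=0$ for every $\tau\subseteq W$ with $|\tau|<k$. It depends only on $K$ and the red sets.

\begin{lemma}\label{kill}
Fix an outcome of $K$ and of the red sets for which $A$ holds. Then $\tH_{k-1}(K)$ has a finite generating set, each member of which lies in $\ker\iota$ with probability at least $\lambda q$ over the choice of the blue sets.
\end{lemma}

\begin{proof}
The complexes $Y_\tau$ increase with $\tau$, and $\tau\in Y_\tau$ when $\tau\in K$. So Lemma \ref{carrier} provides generating cycles $z_\sigma$ in $Y_\sigma$, chosen without reference to the blue sets. For a given $(k-1)$-face $\sigma$, all $2^k$ subsets of $\sigma$ are blue with probability
\[
\prod_{S\subseteq\sigma}t_S\geq2^{-2^k}\prod_{S\subseteq\sigma}p_{S\cup\{v\}}\geq\lambda q .
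\]
When this happens, $\{v\}$ is marked and $Y_\sigma\subseteq L$. Then $z_\sigma$ is a boundary in the cone $v*L\subseteq X$.
\end{proof}

\section{Trivial Cohomology}

\subsection{The expected Betti number}

\begin{proof}[Proof of Theorem \ref{betti}]
For $k=0$, the expectation is the probability that no singleton is marked, which is at most $(1-q)^n\leq e^{-qn}$. For $k\geq1$ and $n=0$, it is zero. We induct on $n$, for all $k$ and $q$ at once. Let $k,n\geq1$, and use the notation of Section 3 with $R=F$.

By \eqref{coker},
\begin{equation}\label{step}
\beta_{k-1}(X)\leq\beta_{k-1}(K)-\dim\ker\iota+\beta_{k-2}(L).
\end{equation}
When $A$ holds, select a basis of $\tH_{k-1}(K)$ from the generating set of Lemma \ref{kill} before revealing the blue sets. The dimension of $\ker\iota$ is at least the number of basis elements that it contains. Linearity of expectation and the bound $\beta_{k-1}(K)\leq n^k$ give
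\begin{equation}\label{drop}
\E[\dim\ker\iota]\geq\lambda q\,\E[\beta_{k-1}(K)1_A]
\geq\lambda q\big(\E[\beta_{k-1}(K)]-n^k\,\P[A^c]\big).
\end{equation}

For $j\leq k-1$ we have $\lambda c_j\geq\lambda c_{k-1}=c_k$. By Lemma \ref{links} and the inductive hypothesis, $\E[\beta_{k-2}(L)]$ and each $\E[\beta_{\dim\tau}(Y_\tau)]$ with $|\tau|<k$ are therefore at most
\[
\eta=n^{k(k-1)}e^{-c_kq(n-1)}.
\]
There are at most $n^{k-1}$ such sets $\tau$, so $\P[A^c]\leq n^{k-1}\eta$ by Markov's inequality. Combining \eqref{step} and \eqref{drop}, we get
\[
\E[\beta_{k-1}(X)]\leq(1-\lambda q)\,\E[\beta_{k-1}(K)]+\big(1+\lambda q\,n^{2k-1}\big)\eta .
\]
Put $a=k(k+1)\geq2$, and apply the inductive hypothesis to $K$. Since $c_kq\leq\lambda q\leq\frac14$,
\begin{align*}
\E[\beta_{k-1}(X)]
&\leq\big(e^{-c_kq}\,n^a+\tfrac54n^{a-1}\big)e^{-c_kq(n-1)}\\
&\leq\big(n^a+2n^{a-1}\big)e^{-c_kqn}
\leq(n+1)^ae^{-c_kqn}.\qedhere
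\end{align*}
\end{proof}

\subsection{The Main Result}

\begin{proof}[Proof of Theorem \ref{main}]
The model $X(n,p_1,p_2,\ldots)$ arises by marking every singleton and marking each set of size $i+1\geq2$ with probability $p_i$. Indeed, the mark is the coin that decides whether the simplex is filled if its boundary appears. For $|\sigma|\leq k$, the product in \eqref{dense} is
\[
\prod_{i=1}^{k}p_i^{\binom{|\sigma|}{i}}\geq\prod_{i=1}^kp_i^{\binom ki}=n^{\epsilon-1},
\qquad\text{where }\ \epsilon=1-\sum_{i=1}^k\alpha_i\binom ki>0 .
\]
So $X$ is $(k,n^{\epsilon-1})$-dense. The vector space $\tH^{k-1}(X,\Q)$ is dual to $\tH_{k-1}(X,\Q)$, so Theorem \ref{betti} and Markov's inequality yield
\[
\P\big[\tH^{k-1}(X,\Q)\neq0\big]\leq(n+1)^{k(k+1)}e^{-c_kn^\epsilon}\longrightarrow0.\qedhere
\]
\end{proof}

\section{Trivial Homology: Integer Coefficients}

\subsection{Removing torsion}

The first half of the vertices will make the homology group finite, and the second half will kill it. We need the following known bound (compare \cite[Section 2]{HKP13}).

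\begin{lemma}\label{torsion}
Let $k\geq1$, and let $K$ be a complex with at most $n$ vertices. If $\tH_{k-1}(K,\Z)$ is finite, then its order is at most $2^{kn^k}$.
\end{lemma}

\begin{proof}
The group lies in the torsion subgroup of the cokernel of $\partial\colon C_k(K)\to C_{k-1}(K)$. Let $r\leq n^k$ be the rank of this map. By the Smith normal form, the order of that subgroup is the greatest common divisor of the $r\times r$ minors. Each column has length $\sqrt{k+1}\leq2^k$, so Hadamard's inequality bounds each minor by $2^{kr}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integer}]
We induct on $k$. The case $k=0$ is as in Theorem \ref{betti}, so let $k\geq1$. The bound is trivial for $n\leq1$ once $C_k\geq2$, so let $V=[n]$ with $n\geq2$. Call a quantity \emph{small} if it is at most $(n+1)^Ce^{-qn/C}$ for some $C$ depending only on $k$. A sum of polynomially many quantities that are small with a common $C$ is again small.

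Let $X_t$ be the complex of faces of $X$ contained in $[t]$. Put $G_t=\tH_{k-1}(X_t,\Z)$ and $m=\lfloor n/2\rfloor\geq n/3$. For $t=m+1,\ldots,n$, build $X_t$ from $K=X_{t-1}$ as in Section 3, with $v=t$, with $R=\Z$, and with fresh colors at each step. Write $L_t$ and $A_t$ for the corresponding complex and event. Let $E_m$ be the event that $G_m$ is finite, and put
\[
E_t=E_{t-1}\cap A_t\cap\{\tH_{k-2}(L_t,\Z)=0\}.
\]
Theorem \ref{betti} over $\Q$ shows that $\P[E_m^c]$ is small. Lemma \ref{links}, the inductive hypothesis and a union bound then show that $\P[E_n^c]$ is small, because every ground set involved has size between $n/3$ and $n$. For $t>m$, on $E_t$ the map $G_{t-1}\to G_t$ is onto by \eqref{coker}, so $G_t$ is finite. For $m\leq t\leq n$, define $\ell_t=\log_2|G_t|$ on $E_t$, and $\ell_t=0$ elsewhere.

We claim that $\E[\ell_t]\leq(1-\lambda q)\E[\ell_{t-1}]$ for $t>m$. Condition on all earlier steps and on the red sets of step $t$. If $E_{t-1}\cap A_t$ fails, then $\ell_t=0$. Otherwise, let $g_1,\ldots,g_s$ be the generators of $G_{t-1}$ from Lemma \ref{kill}. Let $\Gamma_i$ be the subgroup generated by $g_1,\ldots,g_i$, with $\Gamma_0=0$, and let $N$ be the kernel of $G_{t-1}\to G_t$. If $g_i\in N$, then $N\cap\Gamma_i$ maps onto $\Gamma_i/\Gamma_{i-1}$ with kernel $N\cap\Gamma_{i-1}$. Hence
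\[
\log_2|N|=\sum_{i=1}^s\log_2[N\cap\Gamma_i:N\cap\Gamma_{i-1}]
\geq\sum_{i:\,g_i\in N}\log_2[\Gamma_i:\Gamma_{i-1}].
\]
By Lemma \ref{kill}, the last sum has conditional expectation at least $\lambda q\,\ell_{t-1}$. Since $\ell_t\leq\ell_{t-1}-\log_2|N|$ whether or not $E_t$ holds, the claim follows.

Lemma \ref{torsion} gives $\ell_m\leq kn^k$. Therefore
\[
\P[G_n\neq0]\leq\P[E_n^c]+\E[\ell_n]\leq\P[E_n^c]+kn^ke^{-\lambda qn/2},
\]
which is small. The last assertion of the theorem follows by taking $q=n^{\epsilon-1}$, as in the proof of Theorem \ref{main}.
\end{proof}

\subsection{Clique complexes}

We use two published results about $X\sim X(n,p)$, each for a fixed $\delta>0$. If $p\geq((3+\delta)\log n/n)^{1/3}$, then w.h.p.\ $X$ is simply connected \cite[Theorem 3.4]{Kah09}. If $p\leq n^{-1/(k+1)-\delta}$, then w.h.p.\ $X$ collapses onto a complex of dimension at most $k$ \cite[Theorem 1.1]{Mal23}.

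\begin{proof}[Proof of Corollary \ref{bouquet}]
The complex $X\sim X(n,n^{-\alpha})$ is $(k,n^{-k\alpha})$-dense, and $k\alpha<1$. By Theorem \ref{integer}, w.h.p.\ $\tH_j(X,\Z)=0$ for all $j\leq k-1$. Since $1/(k+1)<\alpha<1/3$, both quoted results apply. Thus w.h.p.\ $X$ is simply connected, and $H_k(X,\Z)$ is free and is the only reduced homology group that can be nonzero. By the Hurewicz theorem, a basis of this group is represented by a map from a bouquet of $k$-spheres to $X$. This map is an isomorphism on homology between simply connected complexes, so it is a homotopy equivalence \cite[Corollary 4.33]{Hat02}.
\end{proof}

\end{document}
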